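\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{mathptmx,amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sign}{\mathrm{sign}}
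\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sig}{Sig}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\MHM}{MHM}
\DeclareMathOperator{\MHC}{MHC}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\dom}{dom}

\begin{document}

\title[The Hodge index theorem in K-homology]{The signature operator at 2, self-dual sheaves\\ and the Hodge index theorem in K-homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a finite group $G$ we construct a natural transformation from the Witt group of equivariant self-dual constructible sheaves to equivariant analytic K-homology. No prime is inverted. It takes the intersection complex of an even-dimensional Witt space to the class of the signature operator, which is therefore invariant under equivariant homeomorphisms. On mixed Hodge modules we identify the transformation with the Hodge--Chern class at $y=1$. In particular, the signature operator of a singular projective variety and the graded de Rham complex of its intersection Hodge module have the same integral equivariant K-homology class. This proves the K-theoretical Hodge index conjecture and its equivariant version.
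\end{abstract}

\maketitle

\section{Introduction}

In \cite{ABP1,ABP2}, Albin, Banagl and Piazza studied the K-homology class of the signature operator of an oriented Witt space $X$. They showed that its normalization
\[ \sign_K(X)=2^{-\lfloor \dim X/2\rfloor}[D^\sign_X]\in \K^{\mathrm{an}}_*(X)[\tfrac12] \]
corresponds to the Siegel--Sullivan orientation, and they compared the Gysin maps attached to the two classes. These results require $2$ to be inverted. Their comparison isomorphism
\[ \lambda_c:\K^{\mathrm{top}}_*(X)\longrightarrow \K^{\mathrm{an}}_*(X), \]
which is built from $\mathrm{Spin}^c$ Dirac operators, is integral, and so is the class $[D^\sign_X]$ itself. The purpose of this paper is to identify that class without inverting any prime, and in the presence of a finite group $G$ of symmetries.

On a compact complex $G$-manifold $Y$ the answer is classical. The signature operator has the symbol of the Dolbeault operator twisted by all holomorphic forms, so that
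\begin{equation}\label{eq:smooth}
[D^\sign_Y]=\sum_k[\Omega^k_Y]\cap[\bar\partial_Y]\quad\text{in }\K_0^G(Y).
\end{equation}
On taking indices this becomes the Hodge index theorem. For a singular variety the left hand side is still defined, by means of a wedge metric \cite{Che,ALMP,BLP}. Such a metric is unrelated to the complex structure, and there is no symbol argument. A candidate for the right hand side is the graded de Rham complex of Saito's intersection Hodge module $\IC^H_X$, carried to K-homology by the Riemann--Roch transformation $\alpha$ of Baum, Fulton and MacPherson \cite{BFM}. We prove (Corollary \ref{cor:main}) that for every projective $G$-variety $X$ of pure dimension $n$,
\begin{equation}\label{eq:main}
[D^\sign_X]=\lambda_c\,\alpha\Big(\sum_p(-1)^p\big[\Gr^F_{-p}\DR\,\IC^H_X[-n]\big]\Big)\quad\text{in }\K^G_0(X).
\end{equation}
There is no hypothesis on the singularities or on the fixed sets.

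Formula \eqref{eq:main} is the K-theoretical Hodge index conjecture, formulated by Aligholi for the trivial group and for finite groups in \cite[Conjectures 1.2 and 1.6]{Ali}. Its image in rational homology, for trivial $G$, is the formula $L_*(X)=IT_{1*}(X)$ conjectured in \cite{BSY}. Work on the rational formula includes the cases of rational homology manifolds \cite{FP,FPS}, of Schubert varieties \cite{BSW}, and of toric varieties, surfaces and threefolds \cite{AMS}. Our concern is the information that this formula does not see: the torsion, notably at $2$, and the group action.

We deduce \eqref{eq:main} from two more general results. The first is topological. Let $W^G(X)$ be the Witt group of equivariant self-dual constructible complexes on a compact subanalytic $G$-space. We show that there is a unique natural transformation
\[ \Sig:W^G(X)\longrightarrow\K^G_0(X) \]
which computes the signatures twisted by flat bundles of $C^*$-modules (Theorem \ref{thm:sig}), and that
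\[ \Sig[\IC_X]=[D^\sign_X] \]
for every even-dimensional Witt $G$-space (Theorem \ref{thm:analytic}). Hence the integral class $[D^\sign_X]\in\K_0^G(X)$ is invariant under orientation preserving equivariant homeomorphisms (Corollary \ref{cor:top}). Away from $2$, K-homology classes of self-dual sheaves go back to Cappell, Shaneson and Weinberger \cite{CSW}; see also Woolf \cite{Woo}. For manifolds, topological invariance is due to Sullivan and Teleman \cite{ST}, equivariant versions were studied by Lipschitz methods in \cite{RoW}, and the class at $2$ was analysed by Rosenberg and Weinberger \cite{RW}. Note that $\Sig$ cannot be induced by a map from the L-theory spectrum of $\C$ to the K-theory spectrum, since all such maps are null \cite{LN}.

The second result (Theorem \ref{thm:main}) says that on \emph{all} equivariant mixed Hodge modules over a projective variety
\[ \Sig\circ\Pol=\lambda_c\circ\alpha\circ\MHC_1 . \]
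Here $\Pol$ is the Witt class of a polarization, introduced by Fern\'andez de Bobadilla, Pallar\'es and Saito \cite{FPS}, and $\MHC_y$ is the Hodge--Chern class of \cite{BSY,CMSS}.

Two constructions carry the proofs. In the first we replace $X$ by a hypersurface immersed in $X\times\R$, obtained from Gromov's hyperbolization, whose projection to $X$ factors through a nonpositively curved cube complex. The Baum--Connes isomorphism then recovers the whole K-homology class from a single twisted signature. Since the codimension is one, hypersurfaces adapted to unrelated structures on $X$ can be compared by Poincar\'e--Lefschetz duality alone. This use of codimension one is taken from the proofs by Novikov and Gromov of the invariance of rational Pontrjagin classes \cite{Nov,Gro}. In the second construction we move a variation of Hodge structure, in an algebraic family, to one with no local monodromy eigenvalue equal to $1$. On a branched cover, its signature operator becomes a small perturbation of a smooth elliptic operator, to which \eqref{eq:smooth} applies. Twists by powers of a function are also used by Davis and Vilonen \cite{DV} to compare Hodge filtrations with signatures in representation theory.

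Section \ref{sec:funct} collects the properties of signatures that we need, and Section \ref{sec:sig} constructs $\Sig$. Section \ref{sec:an} compares it with the signature operator. Section \ref{sec:pol} treats Witt classes of Hodge modules, and Section \ref{sec:hodge} proves the Hodge index theorem.

\subsection{Notation}
The group $G$ is finite and need not act faithfully. We write $\K_0^G(X)=\mathrm{KK}^G_0(C(X),\C)$. The Grothendieck group of equivariant coherent sheaves is $G_0^G(X)$, and $\MHM^G(X)$ is the category of algebraic mixed $\Q$-Hodge modules with a $G$-linearization \cite{CMSS}. The dualizing complex is $\omega_X$. The interval $(-1,1)$ is denoted by $J$. If a finite abelian group acts trivially on a space, a subscript $\chi$ denotes the $\chi$-isotypic part of an equivariant object or class on it.

\tableofcontents

\section{Functoriality results for signatures}\label{sec:funct}

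\subsection{Hermitian complexes}
A \emph{tame} $G$-space is a compact invariant subanalytic subset of a real representation of $G$. A \emph{tame map} is a continuous equivariant map with subanalytic graph. Finite simplicial $G$-complexes and projective $G$-varieties are tame, and every tame $G$-space has a tame equivariant triangulation.

We work in the bounded derived category of equivariant sheaves of $\C$-vector spaces with $\R$-constructible cohomology \cite{KS}. A \emph{Hermitian complex} is an object $\cF$ with a perfect Hermitian pairing $\overline\cF\otimes\cF\to\omega_X$. Let $W^G(X)$ be the Witt group of Hermitian complexes in the sense of Balmer \cite{Bal}. It is covariant for tame maps. We shall use two standard relations; see \cite{Bal,Woo} and \cite[\S1]{FPS}.
\begin{itemize}
\item[(W1)] On a projective variety, an algebraically constructible Hermitian complex satisfies $[\cF]=[{}^p\cH^0\cF]$. If $\cF$ is perverse and $L\subset\cF$ is isotropic, then $[\cF]=[L^\perp/L]$.
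\item[(W2)] Let $j:X^\circ\to X$ be the inclusion of an invariant open subanalytic set and $i$ that of its complement. Let $\cG$ be the restriction to $X^\circ$ of a constructible complex, with a perfect Hermitian pairing into $\omega_{X^\circ}[-1]$. Then $i^*Rj_*\cG$ is Hermitian, and $[i_*i^*Rj_*\cG]=0$ in $W^G(X)$, a Lagrangian being $Rj_*\cG$.
\end{itemize}

Let $(V,h)$ be a flat bundle with a flat nondegenerate Hermitian form on an oriented $2m$-manifold. Choose a Riemannian metric and an orthogonal splitting $V=V^+\oplus V^-$ into positive and negative subbundles, and give $V^\pm$ the metric $\pm h$. Let $\tau=\pm i^{k(k-1)+m}*$ on $k$-forms with values in $V^\pm$. The wedge product and $h$ make $V[m]$ a Hermitian complex. We normalize the pairing so that its integral on $m$-forms is $\langle\,\cdot\,,\tau\,\cdot\,\rangle$. This fixes the pairing on the intersection complex of a Witt space as well.

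\subsection{Signatures over $C^*$-algebras}
Let $A$ be a unital $C^*$-algebra. A \emph{Hilbert--Poincar\'e complex} $(\cE,d,T)$ is a bounded complex of Hilbert $A$-modules with the following properties. The differential $d$ is regular, and $D=d+d^*$ is self-adjoint and regular with compact resolvent. The operator $T:\cE^k\to\cE^{-k}$ is bounded and self-adjoint, satisfies $Td=-d^*T$ on $\dom d$, and maps the unreduced cohomology of $d$ isomorphically onto that of $d^*$. The mapping cone of $T$ is then exact, so $D\pm T$ are invertible. Their positive spectral projections differ by a compact operator and define
\[ \sgn(\cE)=[P_+(D+T)]-[P_+(D-T)]\in\K_0(A). \]
This is the Mishchenko--Kasparov signature in the form given by Higson and Roe \cite{HR}. It is constant under norm continuous changes of $T$. If $T^2=1$, it is the index of $D$ for the grading $T$. On complexes of finitely generated projective modules it depends only on the Witt class. Thus it is defined for every \emph{Poincar\'e complex}, that is, every perfect complex with a nondegenerate Hermitian form. (To pass from Koszul signs to the present ones, multiply the form by $(-1)^{k(k-1)/2}$ in degree $k$.) We recall the proof of homotopy invariance from \cite{HR}.

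\begin{lemma}\label{lem:HR}
Let $C$ be a bounded complex of finitely generated projective $A$-modules and $\iota:C\to\dom d$ a quasi-isomorphism. If $(C,\iota^*T\iota)$ is a Poincar\'e complex, then $\sgn(C)=\sgn(\cE)$.
\end{lemma}
\begin{proof}
The maps $T\iota$ and $\iota^*T\iota$ are quasi-isomorphisms, hence so is $\iota^*$. Therefore the operators
\[ T_\theta=\begin{pmatrix}-\cos\theta\;\iota^*T\iota&\sin\theta\;\iota^*T\\ \sin\theta\;T\iota&\cos\theta\;T\end{pmatrix},\qquad 0\le\theta\le\pi/2, \]
make $C\oplus\cE$ a Hilbert--Poincar\'e complex. Replacing $\iota$ by $e^{it}\iota$, $0\le t\le\pi$, joins $D+T_{\pi/2}$ to $D-T_{\pi/2}$ through invertible operators. So the signature vanishes for $T_{\pi/2}$, and hence for $T_0$.
\end{proof}

\subsection{Twisted signatures}
A \emph{flat $A$-bundle} on a $G$-space is an equivariant local system $\cA$ of finitely generated projective Hilbert $A$-modules, on which the holonomy and $G$ act by $A$-linear unitaries. On a compact space it defines a homomorphism
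\[ \mu_\cA:\K_0^G(X)\longrightarrow\K_0(A), \]
the $G$-invariant part of the Kasparov product with $[\cA]$.

When $\cA$ is used as a sheaf we forget the topology of its fibres. For a constructible complex $\cF$ on a locally compact $G$-polyhedron and any invariant open set $O$, Verdier duality gives
\begin{equation}\label{eq:verdier}
R\Gamma(O,\overline{\mathbb D\cF}\otimes\cA)^G\cong\big(R\Gamma_c(O,\cF\otimes\cA)^G\big)^\vee ,
\end{equation}
where $\vee$ is the conjugate of the derived $A$-dual. Indeed, before taking invariants both sides are sheaves in $O$, and on small open stars the assertion is duality for finite-dimensional complexes. On a compact polyhedron, cellular cochains show that $R\Gamma(\cF\otimes\cA)^G$ is perfect. For tame $X$ we therefore have a homomorphism
\[ \sigma_\cA:W^G(X)\longrightarrow\K_0(A),\qquad \sigma_\cA[\cF]=\sgn R\Gamma(X,\cF\otimes\cA)^G . \]
Clearly $\mu_\cA f_*=\mu_{f^*\cA}$ and $\sigma_\cA f_*=\sigma_{f^*\cA}$.

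In the next lemma it is essential that $\rho$ need only be continuous.

\begin{lemma}\label{lem:line}
Let $U$ be a locally compact $G$-polyhedron with a flat bundle $\cA$, and let $\cG$ be a constructible complex with a perfect Hermitian pairing into $\omega_U[-1]$. Let $\rho:U\to J$ be continuous, proper and invariant, and put $\cP=(R\rho_*(\cG\otimes\cA))^G$. Call $c\in J$ \emph{good} if the cohomology sheaves of $\cP$ are constant near $c$. Then for good $c$ the stalk $\cP_c$ is a Poincar\'e complex, and its signature does not depend on $c$.
\end{lemma}
\begin{proof}
The cup product and the trace give a Hermitian pairing $\overline\cP\otimes\cP\to\omega_J[-1]\otimes A=A_J$, and hence forms on the stalks. Let $I=(c,c')$ have good end points and let $I'$ be a slightly larger interval. The restriction $R\Gamma(I',\cP)\to R\Gamma(I,\cP)$ is an isomorphism. It factors through the cohomology of a compact invariant polyhedron lying between $\rho^{-1}(I)$ and $\rho^{-1}(I')$. So $R\Gamma(I,\cP)$ is a retract of a perfect complex, and is perfect. In the triangle
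\[ R\Gamma(I,\cP)\longrightarrow\cP_c\oplus\cP_{c'}\longrightarrow R\Gamma_c(I,\cP)[1] \]
the first term is dual to the third, by \eqref{eq:verdier}. For a short interval both are isomorphic to the stalk, which is therefore a Poincar\'e complex. In general, the forms on $\cP_c$ and $\cP_{c'}$ pull back to the same form on $R\Gamma(I,\cP)$, and the duality says that this complex is a Poincar\'e cobordism between them.
\end{proof}

\section{Aspherical cuts and the transformation $\Sig$}\label{sec:sig}

Our goal in this section is the following result.

\begin{thm}\label{thm:sig}
There is a unique family of homomorphisms $\Sig:W^G(X)\to\K_0^G(X)$, natural for tame maps, such that the diagram
\[ \xymatrix{W^G(X)\ar[rr]^{\Sig}\ar[dr]_{\sigma_\cA}&&\K_0^G(X)\ar[dl]^{\mu_\cA}\\&\K_0(A)&} \]
commutes for every flat bundle $\cA$ on $X$.
\end{thm}

\subsection{Hyperbolization}
We use two known theorems. The first is Gromov's hyperbolization, as developed in \cite[\S4c]{DJ} and \cite[\S7]{CD}. For the $n$-simplex $\Delta$ there is a finite cube complex $\mathcal X$ with a map $\mathcal X\to\Delta$ such that:
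\begin{itemize}
\item for every finite simplicial complex $K$ with a nondegenerate simplicial map to $\Delta$, the fibre product $K\times_\Delta\mathcal X$ is a nonpositively curved cube complex, functorially in $K$;
\item if $K$ triangulates a closed oriented smooth $n$-manifold, then $K\times_\Delta\mathcal X$ is such a manifold too, and its projection to $K$ has degree one and is covered by an isomorphism of stable tangent bundles.
\end{itemize}

The second concerns a finite nonpositively curved cube complex $B$ with an action of $G$. Suppose first that $B$ is connected. Let $\Pi$ be the group of pairs consisting of an element of $G$ and a lift of it to the universal cover $\widetilde B$. The CAT(0) cube complex $\widetilde B$ is a universal proper $\Pi$-space, and $\Pi$ acts properly on a Hilbert space \cite{NR}. By Higson and Kasparov \cite{HK}, the assembly map \cite{BCH}
\[ \K_0^G(B)=\K_0^\Pi(\widetilde B)\longrightarrow\K_0(C^*_{\max}\Pi) \]
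is an isomorphism. It is the map $\mu_{\cA_B}$ for the flat bundle $\cA_B$ given by left multiplication of $\Pi$ on $A_B=C^*_{\max}\Pi$. For disconnected $B$, apply this to one component in each orbit, with its stabilizer, and take the direct sum. Every flat $A$-bundle on $B$ has the form $\cA_B\otimes_{A_B}P$, for a finitely generated projective Hilbert $A$-module $P$ with an action of $A_B$.

Triangulate $S^n$ by its orthants and identify $\Delta$ with the positive one. The sphere folds onto $\Delta$. Put $H=S^n\times_\Delta\mathcal X$, with its degree one projection $\varpi:H\to S^n$. Both $TH\oplus\R$ and $T(S^n\times\R)$ are trivial. By Hirsch's theorem \cite{Hir}, the map $(\varpi,0):H\to S^n\times\R$ is a uniform limit of immersions, which we may take to be real analytic. Their normal line bundles are trivial. We thus obtain an orientation preserving real analytic local diffeomorphism
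\[ \eta:H\times J\longrightarrow S^n\times\R \]
with $\eta(y,s)$ as close to $(\varpi(y),0)$ as we like. For a compact $G$-space $T$ and a continuous invariant map $\Phi:T\to\Delta$, set
\[ U_\Phi=\{(x,t,y,s)\in T\times\R\times H\times J:\ (\Phi(x),t)=\eta(y,s)\},\qquad \pr(x,t,y,s)=x,\quad \rho(x,t,y,s)=s. \]
The projection $U_\Phi\to T\times\R$ is a local homeomorphism, and $\rho:U_\Phi\to J$ is proper. If $\Phi$ is constant with value $x_0$, then
\begin{equation}\label{eq:const}
U_\Phi=T\times\Lambda,\qquad \Lambda=\eta^{-1}(\{x_0\}\times\R).
\end{equation}
The curve $\Lambda$ is oriented by $t$. A regular level of $\rho$ on it is a finite set of signed points. The signs are the local degrees of $H\times\{s\}\to S^n$, so their sum is $1$.

Now let $X$ be tame and $n\geq\max(2,\dim X)$. The barycentric subdivision of an equivariant triangulation has a nondegenerate invariant map $\phi:X\to\Delta$, which sends the barycentre of a $k$-simplex to the $k$th vertex. Let
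\[ B=X\times_\Delta\mathcal X=\{(x,y)\in X\times H:\phi(x)=\varpi(y)\}, \]
with projection $b:B\to X$. This is a nonpositively curved cube complex with a $G$-action. Both $B$ and $X$ are $G$-ANRs, and if $\eta$ is close to $(\varpi,0)$, then the image of $U_\phi$ in $X\times H$ is close to $B$. Fixing such an $\eta$, we obtain a $G$-map and a $G$-homotopy
\begin{equation}\label{eq:r}
r:U_\phi\longrightarrow B,\qquad b\circ r\simeq\pr .
\end{equation}

\subsection{Cuts}
Let $f:T\to X$ be a tame map and $\cF$ a Hermitian complex on $T$. On $U_{\phi f}$ the complex $\pr^*\cF$ has a perfect pairing into $\omega[-1]$. For $c$ outside a discrete subset of $J$, the proper subanalytic function $\rho$ is topologically trivial near $c$, compatibly with a stratification adapted to $\pr^*\cF$. The restriction $\cF^c$ of $\pr^*\cF$ to the tame space $T^c=\rho^{-1}(c)$ is then Hermitian. We call $(T^c,\cF^c)$ a \emph{cut of $\cF$ over $X$}, and still write $r$ for the induced map $T^c\to B$. By Lemma \ref{lem:line}, the element
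\[ s_X(\cF)=\sigma_{r^*\cA_B}[\cF^c]\in\K_0(A_B) \]
does not depend on $c$. Restriction to $T^c$ is exact, and one value of $c$ serves for any finite number of complexes. So $s_X$ is a homomorphism on $W^G(T)$. Proper base change gives $s_X(\cF)=s_X(Rf_*\cF)$.

\begin{lemma}\label{lem:cut}
For $c$ outside a discrete set, $\pr_*[\cF^c]=[\cF]$ in $W^G(T)$.
\end{lemma}
\begin{proof}
Let $\Phi:T\times[0,1]\to\Delta$ be a tame invariant homotopy from $\phi f$ to a constant, stationary near the ends. Take $c$ such that $\rho$ is trivial near $c$ on $U_\Phi$, compatibly with the pull-back of $\cF$. Apply (W2) to the level set $\rho^{-1}(c)\subset U_\Phi$ and its open part over $(0,1)$, and push forward to $T$. One end contributes $\pr_*[\cF^c]$. By \eqref{eq:const}, the other contributes copies of $\pm[\cF]$ whose signs have sum $1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sig}}
Make the above choices for $X$ and define
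\begin{equation}\label{eq:def}
\Sig_X[\cF]=b_*\,\mu_{\cA_B}^{-1}\,s_X(\cF).
\end{equation}
Let $\cA$ be a flat bundle on $X$ and write $b^*\cA=\cA_B\otimes_{A_B}P$. Both $\mu$ and $\sigma$ commute with the map $\K_0(A_B)\to\K_0(A)$ induced by $P$. By \eqref{eq:r} and Lemma \ref{lem:cut},
\begin{equation}\label{eq:twist}
\mu_\cA\Sig_X[\cF]=\sigma_{r^*b^*\cA}[\cF^c]=\sigma_{\pr^*\cA}[\cF^c]=\sigma_\cA[\cF].
\end{equation}

Next let $f:X\to X'$ be tame, and make arbitrary choices for $X'$. Cut $\cF$ over $X$, and cut the result over $X'$. We get a Hermitian complex $\cG$ on a tame space $T$, with maps $\pr:T\to X$, $r:T\to B$ and $r':T\to B'$ such that $br\simeq\pr$ and $b'r'\simeq f\pr$. Lemma \ref{lem:cut}, applied to the second and to the first cut respectively, gives
\[ \sigma_{r^*\cA_B}[\cG]=s_X(\cF),\qquad \sigma_{r'^*\cA_{B'}}[\cG]=s_{X'}(\cF^c)=s_{X'}(Rf_*\cF). \]
Put $\xi=\Sig_T[\cG]$, for any choices on $T$. By \eqref{eq:twist} on $T$, the left hand sides are $\mu_{\cA_B}(r_*\xi)$ and $\mu_{\cA_{B'}}(r'_*\xi)$. Hence
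\[ \Sig_X[\cF]=\pr_*\xi,\qquad\Sig_{X'}f_*[\cF]=f_*\pr_*\xi . \]
This proves naturality. For $f=\mathrm{id}$ it proves independence of the choices. Finally, any transformation as in the theorem satisfies $\Sig[\cF]=\pr_*\Sig[\cF^c]=b_*r_*\Sig[\cF^c]$, and is therefore given by \eqref{eq:def}.\qed

\section{Compatibility of $\Sig$ with the signature operator}\label{sec:an}

We shall evaluate $\Sig$ on two kinds of cycles. A \emph{Witt $G$-space} is a closed oriented smoothly stratified Witt pseudomanifold on which $G$ acts by orientation preserving stratified diffeomorphisms, with invariant control data \cite{ABP1,BLP}. We also assume that it has an equivariant triangulation compatible with the strata. This is automatic for manifolds, for subanalytic spaces, and for the trivial group.

\begin{defn}\label{def:ram}
A \emph{ramified cycle} of dimension $2m$ consists of a finite group $\Gamma$, a closed oriented smooth $(G\times\Gamma)$-manifold $Z^{2m}$, a closed invariant subset $\Sigma$, an equivariant Hermitian bundle $E=E^+\oplus E^-$ on $Z$, and an invariant flat connection $\nabla$ on $E|_{Z\setminus\Sigma}$. The connection preserves the form $h$ equal to $\pm$ the metric on $E^\pm$. Each point of $\Sigma$ must be the centre of a chart $(z_1,\dots,z_k,x)\in\C^k\times\R^{2m-2k}$, with $\Sigma=\{z_1\cdots z_k=0\}$, over which $E$ has a smooth frame with the following properties.
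\begin{itemize}
\item[(a)] $\nabla=d+\sum_jN_j\,d\theta_j$, where $\theta_j=\arg z_j$ and the $N_j$ are constant commuting nilpotent matrices. At the centre, $\|N_j\|\le 1/(20m)$.
\item[(b)] For each $j$, some $\gamma_j\in\Gamma$ multiplies $z_j$ by $\zeta=e^{2\pi i/\ell}$, $\ell\ge3$, and fixes the other coordinates. It acts on the frame by a constant matrix which has none of $1,\zeta,\zeta^{-1}$ as an eigenvalue.
\end{itemize}
\end{defn}

Let $q:Z\to Z/\Gamma$ be the quotient map, $j:Z\setminus\Sigma\to Z$ the inclusion and $V$ the local system of $\nabla$. The stalk of $Rj_*V$ at the centre of a chart is the Koszul complex of the $N_j$, and by (b) it has no $\gamma_1$-invariants. So
\[ \cF_Z=(q_*j_!V[m])^\Gamma=(q_*Rj_*V[m])^\Gamma \]
is a Hermitian complex on $Z/\Gamma$. We also put
\[ [D_Z]=\Big(q_*\big(([E^+]-[E^-])\cap[D_Z^\sign]\big)\Big)^\Gamma\in\K_0^G(Z/\Gamma). \]
For a Witt $G$-space $Z$ of dimension $2m$ we put $\Gamma=1$, $E=\C$, $\cF_Z=\IC_Z$ and $[D_Z]=[D^\sign_Z]$. By a \emph{cycle} we mean an object of either kind. The desired compatibility is:

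\begin{thm}\label{thm:analytic}
Let $Z$ be a cycle, $X$ a tame $G$-space and $f:Z/\Gamma\to X$ a continuous $G$-map such that $Rf_*\cF_Z$ is constructible. Then
\[ \Sig[Rf_*\cF_Z]=f_*[D_Z]\quad\text{in }\K_0^G(X). \]
\end{thm}

\begin{cor}\label{cor:top}
Let $f:Z\to X$ be an orientation preserving equivariant homeomorphism between even-dimensional Witt $G$-spaces. Then $f_*[D^\sign_Z]=[D^\sign_X]$ in $\K_0^G(X)$.
\end{cor}
\begin{proof}
By the topological invariance of the intersection complex \cite{GM}, there is a unique isomorphism $f_*\IC_Z\cong\IC_X$ extending the identity on the common regular part. By uniqueness it is equivariant and respects the pairings. Apply Theorem \ref{thm:analytic} to $f$ and to $\mathrm{id}_X$.
\end{proof}

The proof of the theorem occupies the remainder of this section.

\subsection{The $L^2$ complex of a cycle}
Give $Z$ an invariant metric: a suitably scaled wedge metric in the Witt case, and a smooth one in the ramified case. Let $d$ be the de Rham differential on $\Gamma$-invariant $E$-valued $L^2$ forms over the regular part, respectively over $Z\setminus\Sigma$. Let $\cL$ be the complex of fine sheaves on $Z/\Gamma$ consisting of the invariant forms $u$ such that $u$ and $du$ are locally $L^2$.

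\begin{lemma}\label{lem:L2}
The minimal and maximal extensions of $d$ coincide. The operator $D=d+d^*$, graded by $\tau$, has compact resolvent and represents $[D_Z]$. Moreover $\cL[m]$, with the pairing given by integration, is isometric to $\cF_Z$.
\end{lemma}
\begin{proof}
For Witt spaces this is Cheeger's theory \cite{Che,ALMP,BLP}; a pairing on $\IC_Z$ is determined by its restriction to the regular part.

Let $Z$ be ramified. Choose a smooth invariant unitary connection $\nabla^0$ preserving $E^\pm$. The associated twisted signature operator $D_0$, acting on $\Gamma$-invariant forms, is self-adjoint on the Sobolev space $H^1$ and represents $[D_Z]$.

Consider a chart as in Definition \ref{def:ram}. Since the $\gamma_j$ are isometries, we may rescale the $z_j$ and change $x$ linearly so that the metric is Euclidean at the centre. Expand a $\gamma_j$-invariant form in the $dz_i,d\bar z_i,dx_i$ and in a constant eigenframe of $\gamma_j$ that is orthonormal at the centre. By (b), every coefficient transforms by a nontrivial character of $\langle\gamma_j\rangle$, so it has mean zero on the $\theta_j$-circles. If $u$ is invariant under the $\gamma_j$ and supported in a small enough chart, Wirtinger's inequality gives
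\[ \big\|\,|d\theta_j|\,u\,\big\|\le2\|\nabla^0u\|+C\|u\|. \]
In such a chart, $D-D_0$ is a bundle map of norm at most $\frac{2}{10m}\sum_j|d\theta_j|+C$, by (a), and there are at most $m$ indices $j$. We patch these estimates using functions $\varphi_i$ with $\sum\varphi_i^2=1$, each invariant under the $\gamma_j$ of its chart. Together with the Weitzenb\"ock formula for $D_0$ this yields
\[ \|(D-D_0)u\|\le\tfrac12\|D_0u\|+C\|u\| \]
for $\Gamma$-invariant $u\in H^1$. By the Kato--Rellich theorem, all operators on the segment from $D_0$ to $D$ are self-adjoint on $H^1$. They anticommute with $\tau$, because $\nabla$ preserves $h$, and they form a homotopy of unbounded Kasparov modules. Forms compactly supported off $\Sigma$ are dense in $H^1$, as $\Sigma$ has codimension two. So $D$ is essentially self-adjoint on them, which forces $d_{\min}=d_{\max}$ \cite{BL}.

Off $\Sigma$, the complex $\cL$ resolves $(q_*V)^\Gamma$. In a chart let $v=\partial/\partial\theta_1$. Then $d\iota_v+\iota_vd=\mathrm{Lie}_v+N_1$. On $\gamma_1$-invariant forms, the spectrum of $\mathrm{Lie}_v$ lies in $i(\Z\setminus0)$ by (b). As $N_1$ is nilpotent and commutes with it, $\iota_v(\mathrm{Lie}_v+N_1)^{-1}$ is a bounded contracting homotopy. The stalk of $\cL$ at the centre is a direct summand of the complex of $\gamma_1$-invariant germs, so it is acyclic. Hence $\cL[m]\cong\cF_Z$. A pairing on this extension by zero is determined off $\Sigma$.
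\end{proof}

\begin{prop}\label{prop:index}
Let $\cA$ be a flat bundle on $Z/\Gamma$ such that $R\Gamma(\cF_Z\otimes\cA)^G$ is a Poincar\'e complex. Then its signature is $\mu_\cA[D_Z]$.
\end{prop}
The hypothesis is automatic for a triangulated cycle. We state the proposition in this way because its proof uses no triangulation.
\begin{proof}
A partition of unity by functions with bounded differentials exhibits $\cA$ as the range of a projection with bounded differential. The twisted differential $d_\cA$ on the Hilbert $A$-module of $\cA$-valued $L^2$ forms is then a bounded perturbation of a compression of $d\otimes1$. So $d_\cA+d_\cA^*$ is self-adjoint and regular with compact resolvent, and represents the Kasparov product of $[\cA]$ and $[D_Z]$. The $G$-invariant part, shifted by $m$ and equipped with $T=\tau$, is a Hilbert--Poincar\'e complex with signature $\mu_\cA[D_Z]$.

For open $O\subset Z/\Gamma$, let $W(O)$ be the complex of invariant forms $u$ over $O$ with $u,du\in L^2$, equipped with the graph norm. The domain of $d_\cA$ is the space of global sections of a complex $\widehat\cL$ of fine sheaves. Its stalk at $x$ is the direct limit of the Hilbert modules $W(O)\mathbin{\widehat\otimes}P$, where $P=\cA_x$. By Lemma \ref{lem:HR}, it suffices to prove that $\cL\otimes\cA\to\widehat\cL$ is a quasi-isomorphism on stalks.

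Bounded linear functionals on $P$ induce slice maps $W(O)\mathbin{\widehat\otimes}P\to W(O)$, which commute with $d$ and separate points. They show that the map is injective on cohomology. They also show that the cocycles in $W^k(O)\mathbin{\widehat\otimes}P$ form the module $K\mathbin{\widehat\otimes}P$, where $K\subset W^k(O)$ is the Hilbert space of cocycles.

As $H^k(\cL_x)$ is finite-dimensional, there is a finite-dimensional subspace $F\subset K$ with the same image in $H^k(\cL_x)$ as $K$. Let $O_i\subset O$ be a countable basis of neighbourhoods of $x$. The Hilbert spaces
\[ \{(u,v,w)\in K\times W^{k-1}(O_i)\times F:\ u=dv+w\text{ on }O_i\} \]
project to $K$, and their images cover $K$. By the Baire and open mapping theorems, one of the projections is onto, and so has a bounded linear section. Tensoring this section with $P$ shows that every element of $K\mathbin{\widehat\otimes}P$ is cohomologous on $O_i$ to an element of $F\otimes P$. This proves surjectivity.
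\end{proof}

\subsection{Proof of Theorem \ref{thm:analytic}}
We need the bordism invariance of the signature class \cite[Thm.~2]{RW}, \cite[Prop.~4.4]{ABP1}, and recall why it is integral and equivariant in even dimensions. The signature operator on the interior of an odd-dimensional bordism $M$ defines an equivariant odd K-homology class. On the open collar this class is the exterior product of $[D^\sign_{\partial M}]$ with the generator for the interval, with no factor of $2$. So $[D^\sign_{\partial M}]$ is its boundary up to sign, and maps to zero in the K-homology of $M$.

Let $U=U_{\phi fq}$. The local homeomorphism $U\to Z\times\R$ gives $U$ an orientation, a smooth stratification with invariant control data, and a PL structure. Apply Lemma \ref{lem:line} to $U/\Gamma$ and to the pull-backs of $\cF_Z$ and $\cA_B$. By proper base change, the resulting complex $\cP$ on $J$ is the one which defines $s_X(Rf_*\cF_Z)$. Hence there is a good value $c<0$, and $\sgn\cP_c=s_X(Rf_*\cF_Z)$.

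Change $\rho$ slightly, within a compact subset of $\rho^{-1}(0,1)$, to an invariant function $\rho'$ which is smooth and controlled near the level $\frac12$. This does not affect $\cP$ near $c$. Let $c'$ be close to $\frac12$ and regular on all strata, and put $Z'=\rho'^{-1}(c')$. Then $Z'$ has an invariant bicollar, and apart from the triangulation it is a cycle of the same kind as $Z$. In the Witt case it has the same links. In the ramified case we pull back $\Sigma$, $E$ and $\nabla$. At the centre of a chart $d\rho'$ is invariant under the $\gamma_j$, so it vanishes in the $z_j$-directions. The $z_j$ therefore remain part of a chart on $Z'$, and (a) and (b) persist.

The value $c'$ is good for $\rho'$, and the stalk there is $R\Gamma(\cF_{Z'}\otimes r^*\cA_B)^G$. Lemma \ref{lem:line} and Proposition \ref{prop:index} give
\[ s_X(Rf_*\cF_Z)=\mu_{\cA_B}\,r_*[D_{Z'}]. \]
By \eqref{eq:def} and \eqref{eq:r}, it follows that $\Sig[Rf_*\cF_Z]=f_*\pr_*[D_{Z'}]$.

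It remains to show that $\pr_*[D_{Z'}]=[D_Z]$. Let $\Phi:Z\times[0,1]\to\Delta$ be an invariant homotopy from $\phi fq$ to a constant, stationary near the ends. The space $U_\Phi$ is smoothly stratified through its local homeomorphism to $Z\times[0,1]\times\R$. We may obtain $\rho'$ by smoothing $\rho$ on all of $U_\Phi$, leaving it unchanged near the constant end, where it is already smooth. For generic $c'$, the level set is an equivariant bordism over $Z$ from $Z'$ to a union of copies of $\pm Z$. The signs have sum $1$, by \eqref{eq:const}. Thus $\pr_*[D^\sign_{Z'}]=[D^\sign_Z]$ in $\K_0^{G\times\Gamma}(Z)$. Capping with $[E^+]-[E^-]$ and taking $\Gamma$-invariants finishes the proof.\qed

\section{Witt classes of Hodge modules}\label{sec:pol}

Let $Y$ be a projective $G$-variety. The Hodge--Chern class
\[ \MHC_y[M]=\sum_{i,p}(-1)^i[\cH^i\Gr^F_{-p}\DR M]\,(-y)^p\in G_0^G(Y)[y^{\pm1}] \]
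is defined on $\K_0(\MHM^G(Y))$ and commutes with push-forward \cite{BSY,CMSS}. In this section we recall its topological counterpart and show that both are constant in families.

\subsection{The homomorphism $\Pol$}
Let $M$ be pure of weight $w$, with underlying perverse sheaf $K$. By averaging, it has an invariant polarization $S$. We trivialize Tate twists by $2\pi i$, so that $S:K\otimes K\to\omega_Y$ is $(-1)^w$-symmetric. Put
\[ \Pol(M)=\big[K_\C,\ \mathbf i^{\,w}S(\bar\cdot,\cdot)\big]\in W^G(Y). \]
Here $\mathbf i=\pm i$ is fixed so that, when $Y$ is a point, this form has sign $(-1)^p$ on $H^{p,q}$. Note that $\Pol(M(1))=-\Pol(M)$. For mixed $M$ put $\Pol(M)=\sum_w\Pol(\Gr^W_wM)$.

For a polarized variation of Hodge structure $\cV$ on a smooth dense open subset of $Y$, we write $\IC^H(\cV)$ for the associated pure Hodge module. We write $h$ for the flat Hermitian form given by the polarization which has sign $(-1)^p$ on $\cV^{p,q}$.

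The next proposition is the equivariant Hermitian form of \cite[Theorem 3]{FPS}, and the first two parts have the same proof.

\begin{prop}\label{prop:pol}
\begin{enumerate}
\item $\Pol$ is a well-defined homomorphism $\K_0(\MHM^G(Y))\to W^G(Y)$.
\item It commutes with push-forward along equivariant morphisms of projective varieties.
\item If $Y$ has pure dimension $d$, then $\Pol(\IC^H(\cV))=(-1)^d[\IC(\cV_\C),h]$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Two invariant polarizations differ by an equivariant self-adjoint automorphism. Its eigenvalues are positive, as one sees at the generic point of each strict support. A real polynomial in it is a square root, and gives an isometry. Additivity holds because $\Gr^W$ is exact and pure equivariant modules are semisimple.

(2) Let $f$ be the morphism, $M$ pure, and $L$ an invariant ample class. By \cite[Th\'eor\`eme 5.3.1]{Sai88}, the $\cH^jf_*M$ have a Lefschetz decomposition, and $(-1)^{l(l-1)/2}S(\cdot,L^l\cdot)$ polarizes the primitive part $P^{-l}$, of weight $w-l$. The string generated by $P^{-l}$ consists of $l+1$ successive Tate twists. So it contributes nothing to $\Pol(f_*M)$ if $l$ is odd, and $\Pol(P^{-l})$ if $l=2k$. The form defining $\Pol(P^{-2k})$ is $\mathbf i^{\,w}S(L^k\bar\cdot,L^k\cdot)$. Summing over $k$ gives the class of ${}^p\cH^0Rf_*K_\C=\bigoplus_kL^kP^{-2k}$, which is $f_*\Pol(M)$ by (W1).

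(3) By \cite[5.2.12]{Sai88}, the polarizations of $\cV$ and $\IC^H(\cV)$ correspond up to a universal sign. So the formula holds with some sign depending only on $d$ and the weight. To find it, let $C$ be an elliptic curve with an automorphism of order three fixing the origin. Take $Y=C^d$, let $\cV$ be a constant Tate twist of $\Q$ or of $H^1(C)$, and let $(\Z/3)^{d+1}$ act factorwise. Push forward to a point and take equivariant signatures. By (2), $\Pol(\IC^H(\cV))$ gives $(-1)^d$ times the nonzero virtual representation
\[ \Big(\sum_p(-1)^p\Gr_F^p\cV\Big)\Big(\sum_k\chi(Y,\Omega^k_Y)\Big). \]
By \eqref{eq:smooth}, $[\IC(\cV_\C),h]$ gives this representation itself.
\end{proof}

\subsection{Specialization}
Let $Y$ be smooth, and let $G$ act trivially on $\mathbb A^1$, with coordinate $t$. For $c\in\C$ let $\psi_c:\MHM^G(Y\times\mathbb A^1)\to\MHM^G(Y)$ be the nearby cycle functor of $t-c$, with all monodromy eigenvalues included. The first assertion below is a form of Sch\"urmann's specialization theorem \cite{Schu}.

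\begin{prop}\label{prop:spec}
Let $\cM$ be a pure equivariant Hodge module on $Y\times\mathbb A^1$. Then
\[ \MHC_y(\psi_0\cM)=\MHC_y(\psi_1\cM)\qquad\text{and}\qquad\Pol(\psi_0\cM)=\Pol(\psi_1\cM). \]
\end{prop}
\begin{proof}
We use left $\mathcal D$-modules and the decreasing $V$-filtration along $t=c$. Then $\psi_c\cM=\bigoplus_{-1<a\le0}\Gr_V^a\cM$ with the induced Hodge filtration, and $t-c$ maps $F_pV^{>-1}$ isomorphically onto $F_pV^{>0}$ \cite[3.2.1]{Sai88}. Let $i_c^*$ be restriction to $t=c$ on Grothendieck groups. It kills sheaves supported on $t=c$, such as $F_p\cM/F_pV^{>-1}$. Hence
\[ [F_p\psi_c\cM]=i_c^*[F_pV^{>-1}]=i_c^*[F_p\cM]. \]
By homotopy invariance of $G_0^G$, this does not depend on $c$. The coefficients of $\MHC_y$ are combinations of these classes and of the $[\Omega^k_Y]$, so the first assertion follows.

Let $(K,S)$ be the polarized perverse sheaf of $\cM$, of weight $w$. Let $N$ be the logarithm of the unipotent part of the monodromy on the perverse sheaf $\psi_cK$. It is skew for $\psi_cS$. The weight filtration is the monodromy filtration centred at $w-1$, and $\psi_cS(\cdot,N^l\cdot)$ polarizes the primitive part $P_l$, of weight $w-1+l$ \cite[5.2.10]{Sai88}. As before, only the strings with $l=2k$ contribute to $\Pol$, and each contributes $\Pol(P_{2k})$. The form defining this class is $\mathbf i^{\,w-1}\psi_cS(N^k\bar\cdot,N^k\cdot)$. Their sum is the form on $\Gr^W_{w-1}=\bigoplus_kN^kP_{2k}$. By (W1), applied to the isotropic subsheaf $W_{w-2}$,
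\[ \Pol(\psi_c\cM)=\big[\psi_cK_\C,\ \mathbf i^{\,w-1}\psi_cS\big]. \]

Choose a Whitney stratification adapted to $K$. The function $t$ is a stratified submersion away from finitely many values. Join $0$ to $1$ by a circular arc $\gamma$ whose interior $\gamma^\circ$ avoids them. The restriction $\cG$ of $K_\C[-1]$ to $Y\times\gamma^\circ$ is noncharacteristic, so $\mathbf i^{\,w-1}S$ induces a perfect Hermitian pairing on it into $\omega_{Y\times\gamma^\circ}[-1]$. Nearby cycles may be computed along an arc. So the restrictions of $Rj_*\cG$ to the two ends of $Y\times\gamma$ are $\psi_0K_\C$ and $\psi_1K_\C$, with their induced pairings and opposite boundary orientations. Apply (W2) and push forward to $Y$.
\end{proof}

\section{Compatibility of $\Sig$ with the Hodge--Chern class and the Dolbeault operator}\label{sec:hodge}

Let $\lambda_c\circ\alpha:G_0^G(X)\to\K_0^G(X)$ be the Riemann--Roch transformation followed by the comparison isomorphism; see \cite{BFM,ABP2} and, for the equivariant case, \cite[\S3]{Ali}. It commutes with push-forward, and on a smooth variety it sends a bundle $E$ to $[E]\cap[\bar\partial]$. These two properties characterize it, by resolution of singularities. In particular it commutes with taking isotypic parts. Our main result is the following.

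\begin{thm}\label{thm:main}
For every projective $G$-variety $X$, the diagram
\[ \xymatrix@C=45pt{\K_0(\MHM^G(X))\ar[r]^-{\MHC_1}\ar[d]_{\Pol}&G_0^G(X)\ar[d]^{\lambda_c\circ\alpha}\\ W^G(X)\ar[r]^{\Sig}&\K_0^G(X)} \]
commutes.
\end{thm}

\begin{cor}\label{cor:main}
Let $X$ be a projective $G$-variety of pure dimension $n$, with any structure of Witt $G$-space inducing its complex orientation. Then
\[ [D_X^\sign]=\lambda_c\,\alpha\big(\MHC_1(\IC^H_X[-n])\big)\quad\text{in }\K_0^G(X). \]
In particular, the right hand side is invariant under orientation preserving equivariant homeomorphisms.
\end{cor}
\begin{proof}
By Proposition \ref{prop:pol}(3), $\Pol(\IC^H_X[-n])=[\IC_X]$. By Theorem \ref{thm:analytic}, $\Sig[\IC_X]=[D^\sign_X]$. Now apply Theorem \ref{thm:main} and Corollary \ref{cor:top}.
\end{proof}

The localized Chern characters of the two sides are identified in \cite[Theorem 1.5 and \S3]{Ali}. It follows that, for every $g\in G$, Banagl's equivariant $L$-class $L_*(X,g)$ is the image in $H_*(X;\C)$ of the equivariant Hirzebruch class $IT_{1*}(X,g)$ of \cite{CMSS}. This holds whether or not the inclusion of $X^g$ is normally nonsingular.

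We prove the theorem after two geometric lemmas.

\subsection{Branched covers}
Let $Y$ be a smooth projective $G$-variety of pure dimension $d$. Call a divisor $D=\sum D_i$ \emph{admissible} if it has simple normal crossings and each $D_i$ is smooth and invariant, though possibly disconnected. Put $a=|G|$. Each $\cO(aD_i)$ descends to a line bundle on $Y/G$. A very ample linear system on $Y/G$ pulls back to a system of invariant divisors without base points. By Bertini's theorem, $D$ stays admissible when general members of such systems are added to it.

The following is Kawamata's covering construction \cite{Kaw}, carried out with invariant functions.

\begin{lemma}\label{lem:cover}
Let $D$ be admissible and $\ell\ge1$. There are a finite abelian group $\Gamma_1$ and a smooth projective $(G\times\Gamma_1)$-variety $Z$ with $Z/\Gamma_1=Y$, with the following property. Near each point of $Z$, suitable local equations of the $D_i$ through its image pull back to $z_i^\ell$, where the $z_i$ are part of a coordinate system, and the rotation of each $z_i$ by $e^{2\pi i/\ell}$ is given by an element of $\Gamma_1$.
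\end{lemma}
\begin{proof}
Let $A$ be the pull-back of a sufficiently ample divisor on $Y/G$. Choose invariant rational functions $f_{ik}$, $1\le k\le d$, with divisors $aD_i+H_{ik}-\ell aA$, such that $D+\sum H_{ik}$ is admissible. Let $Z$ be the normalization of $Y$ in the algebra obtained by adjoining $(\ell a)$th roots of all the $f_{ik}$, and let $\Gamma_1$ be the corresponding product of groups of roots of unity. The group $G$ acts on $Z$, fixing the roots.

A point of $D_i$ lies on at most $d-1$ of the $H_{ik}$. So, locally analytically, $Z$ is a disjoint union of copies of the cover obtained by extracting $\ell$th roots of the equations of the $D_i$ and $(\ell a)$th roots of the equations of the $H_{ik}$ through the point. This cover is smooth, and $\Gamma_1$ contains its deck transformations.
\end{proof}

\subsection{Extension of the Hodge bundles}
Let $Z$ be a smooth projective $G$-variety of dimension $m$ and $\Sigma=\bigcup\Sigma_j$ an invariant divisor with simple normal crossings. Let $\cW$ be an equivariant polarized variation of Hodge structure on $Z\setminus\Sigma$ with unipotent local monodromy. Deligne's extension $\overline\cW$ has local frames $\mathbf e$ in which
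\[ \nabla=d+\sum_jR_j\frac{dz_j}{z_j},\qquad h=h_0\prod_j|z_j|^{2R_j}. \]
Here $h_0$ is a constant matrix, and the $R_j$ are constant, commuting, nilpotent and self-adjoint for $h$. Being a multiple of the logarithm of the monodromy, $R_j$ is a well-defined flat endomorphism of $\overline\cW$ on a neighbourhood of $\Sigma_j$. We use three standard facts \cite{Schm,CKS,Kas}:
\begin{itemize}
\item the Hodge filtration extends to a filtration of $\overline\cW$ by subbundles;
\item in the frame $\mathbf e$, the Hodge metric and its inverse are bounded by powers of $\prod_j|\log|z_j||$;
\item the Hodge norm of $R_j$ is $O(1/|\log|z_j||)$.
\end{itemize}
The last two are the norm estimates for $\cW$ and for $\mathrm{End}\,\cW$.

\begin{lemma}\label{lem:ext}
The flat bundle $(\cW_\C,h)$ extends to a smooth equivariant Hermitian bundle $E=E^+\oplus E^-$ on $Z$ which satisfies condition \textup{(a)} of Definition \ref{def:ram}, and
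\[ E^+\cong\bigoplus_{p\text{ even}}\Gr_F^p\overline\cW,\qquad E^-\cong\bigoplus_{p\text{ odd}}\Gr^p_F\overline\cW . \]
A group element which acts by rotating the coordinates $z_j$ acts on the frame in \textup{(a)} and on $\mathbf e$ by the same constant matrix.
\end{lemma}
\begin{proof}
Let $r_j$ be the norm of the canonical section of $\cO(\Sigma_j)$, for metrics permuted by $G$. Let $\beta$ be a smooth nondecreasing function with $\beta(x)=x$ for $x\le\frac12$ and $\beta(x)=1$ for $x\ge1$. For small $\eps>0$ put
\[ \beta_j=\beta(r_j/\eps),\qquad Q=\prod_j\beta_j^{-R_j}. \]
This is an equivariant smooth automorphism of $\cW_\C$ over $Z\setminus\Sigma$. Let $E$ be the smooth bundle $\overline\cW$, identified with $\cW_\C$ off $\Sigma$ by $Q$. So it carries the form $h^E=h(Q\cdot,Q\cdot)$ and the connection $\nabla^E=Q^{-1}\nabla Q$. In a chart, the functions $s_j=|z_j|/\beta_j$ extend smoothly and are positive. Therefore $Q^{-1}\prod_j|z_j|^{-R_j}\mathbf e$ is a smooth frame of $E$. In it, $h^E=h_0$ and $\nabla^E=d+\sum_jiR_j\,d\theta_j$. Rotations preserve the span of $\mathbf e$ and commute with this change of frame, which proves the last assertion.

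It remains to split $E$. We work in finitely many charts chosen independently of $\eps$. For a point $z$, let $z'$ be obtained by replacing each boundary coordinate $z_j$ by $s_j(z)e^{i\theta_j}$, with any $\theta_j$ if $z_j=0$. Then
\[ |z-z'|\le C\eps,\qquad |z'_j|\ge \eps/C,\qquad h^E(z)=h(z')\ \text{ as matrices in the frame }\mathbf e. \]
We have $F(z)=gF(z')$ for a matrix $g=1+O(\eps)$. The Hodge metric at $z'$ agrees with the Euclidean one up to a power of $|\log\eps|$. So $g-1$ has Hodge norm at most $\eps^{1/2}$ at $z'$, for small $\eps$. In a suitable orthonormal basis for that metric, the pair $(h(z'),F(z'))$ has a fixed standard form. It follows, uniformly in $z$, that $h^E(z)$ is nondegenerate on each $F^p(z)$, and definite of sign $(-1)^p$ on the orthogonal complement of $F^{p+1}(z)$ in $F^p(z)$.

Let $E^+$ and $E^-$ be the sums of these complements over even and odd $p$. The resulting metric at $z$ is within a factor $2$ of the Hodge metric at $z'$. If $z\in\Sigma_j$, then $|z_j'|\le C\eps$, so $\|R_j\|\le C/|\log\eps|$. For small $\eps$ this is less than $1/(20m)$.
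\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $\Gamma$ be a finite abelian group acting trivially on $X$, and $\chi$ a character of $\Gamma$. Let $\pi:Y\to X$ be a morphism of projective $(G\times\Gamma)$-varieties. For $M\in\MHM^{G\times\Gamma}(Y)$ put
\[ \delta_\chi(M)=\Sig\big((\pi_*\Pol M)_\chi\big)-\lambda_c\alpha\big((\pi_*\MHC_1M)_\chi\big)\in\K_0^G(X). \]
This is additive in $M$. By Proposition \ref{prop:pol}(2), it is unchanged by push-forward over $X$. We show that it vanishes for all $\Gamma,\chi,Y,M$, by induction on the dimension $d$ of the support of $M$, starting with the empty support.

\medskip\noindent{\bf Step 1: reduction to a variation.}
Put $G'=G\times\Gamma$. By induction, $\delta_\chi(M)$ depends only on the restriction of $M$ to the generic points of the $d$-dimensional components of its support. Using the weight filtration and equivariant resolution of singularities, we may therefore assume that $Y$ is smooth of pure dimension $d$ and that $M=\IC^H(\cV)$. Here $\cV$ is an equivariant polarized variation on the complement of an admissible divisor $D_0$. Write $\delta_\chi(\cV)$ for $\delta_\chi(M)$. The local monodromy of $\cV$ is quasi-unipotent. Let $o$ be a common multiple of the orders of its eigenvalues.

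\medskip\noindent{\bf Step 2: removing the eigenvalue $1$.}
Let $a=|G'|$ and choose an odd prime $\nu$ not dividing $ao$. Choose an invariant rational function $f$ with divisor $aD_0+H_1-H_2$, such that $D=D_0+H_1+H_2$ is admissible. For an invertible function $g$, let $\cK(g)$ be the direct image of $\Q$ along the cover $u^\nu=g$. This is a variation of type $(0,0)$ with an action of the group $\mu_\nu$ of $\nu$th roots of unity, which acts trivially on the base. Fix a faithful character $\kappa$ of $\mu_\nu$.

Apply Proposition \ref{prop:spec}, for the group $G'\times\mu_\nu$, to the module
\[ \cM=\IC^H\big(\cV\otimes\cK(1-t+tf)\big)\quad\text{on }Y\times\mathbb A^1 . \]
It is smooth near the generic points of $Y\times\{0\}$ and $Y\times\{1\}$. So $\psi_0\cM$ and $\psi_1\cM$ are generically given by $\cV\otimes\Q[\mu_\nu]$ and by $\cV'=\cV\otimes\cK(f)$. The induction hypothesis gives
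\[ \delta_\chi(\cV)=\delta_{\chi\kappa}(\cV\otimes\Q[\mu_\nu])=\delta_{\chi\kappa}(\psi_0\cM)=\delta_{\chi\kappa}(\psi_1\cM)=\delta_{\chi\kappa}(\cV'). \]
Around every component of $D$, the monodromy of $\cK(f)_\kappa$ is a primitive $\nu$th root of unity. Hence the monodromy eigenvalues of $\cV'_\kappa$ are $(\nu o)$th roots of unity different from $1$. Writing $j$ for the inclusion of $Y\setminus D$, we conclude that
\begin{equation}\label{eq:clean}
j_!\cV'_\kappa[d]=\IC(\cV'_\kappa)=Rj_*\cV'_\kappa[d].
\end{equation}

\medskip\noindent{\bf Step 3: the topological term.}
Apply Lemma \ref{lem:cover} to $G'$, $D$ and $\ell=2\nu o$. Let $q:Z\to Y$ be the cover and $\Sigma=q^{-1}(D)_{\mathrm{red}}$. Put $\Gamma'=\Gamma\times\mu_\nu\times\Gamma_1$, and let $\chi'$ be the character $\chi\kappa$, extended trivially to $\Gamma_1$. The variation $\cW=q^*\cV'$ has unipotent local monodromy. Let $E$ be the bundle that Lemma \ref{lem:ext} provides for the group $G\times\Gamma'$.

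The rotation $\gamma_j\in\Gamma_1$ of $z_j$ acts on the Deligne frame of $\overline\cW_\kappa$. Up to inversion, its eigenvalues are the monodromy eigenvalues of $\cV'_\kappa$. They differ from $1$ and have order dividing $\ell/2$, so they also differ from $e^{\pm2\pi i/\ell}$. Thus $Z$, with the group $\Gamma'$ and the bundle $E_\kappa\otimes\chi'^{-1}$, is a ramified cycle. By \eqref{eq:clean} and Proposition \ref{prop:pol}(3), the push-forward of $[\cF_Z]$ to $X$ is $(-1)^d(\pi_*\Pol\IC^H(\cV'))_{\chi\kappa}$. By Theorem \ref{thm:analytic} and Lemma \ref{lem:ext}, the first term of $\delta_{\chi\kappa}(\cV')$ is
\begin{equation}\label{eq:topterm}
(-1)^d\Big((\pi q)_*\big(\xi\cap[D^\sign_Z]\big)\Big)_{\chi'},\qquad \xi=\sum_p(-1)^p[\Gr_F^p\overline\cW_\kappa].
\end{equation}

\medskip\noindent{\bf Step 4: the Hodge term.}
By \eqref{eq:clean}, the morphism of mixed Hodge modules $\IC^H(\cV')\to j_*\cV'[d]$ is an isomorphism on the $\kappa$-parts of the underlying filtered $\mathcal D$-modules. Its target is the $\Gamma_1$-invariant part of $q_*j_*\cW[d]$. The de Rham complex of $j_*\cW$ is filtered quasi-isomorphic to the logarithmic de Rham complex of $\overline\cW$ \cite[3.11]{Sai90}. Therefore
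\[ \big(\MHC_1\IC^H(\cV')\big)_\kappa=(-1)^d\Big(q_*\big(\xi\cdot\textstyle\sum_k[\Omega^k_Z(\log\Sigma)]\big)\Big)^{\Gamma_1}. \]
The quotient $\Omega_Z^k(\log\Sigma)/\Omega^k_Z$ is filtered by the number of logarithmic poles. By taking residues, its graded pieces are locally sums of the sheaves $\Omega^{k-|I|}_{\Sigma_I}$, where $\Sigma_I=\bigcap_{j\in I}\Sigma_j$ and $I\ne\emptyset$. For $j\in I$, the rotation $\gamma_j$ fixes $\Sigma_I$ pointwise and acts trivially on this summand, while it has no invariants in $\Gr^p_F\overline\cW_\kappa|_{\Sigma_I}$. So these pieces contribute nothing to the $\Gamma_1$-invariants, and we may replace $\Omega_Z^k(\log\Sigma)$ by $\Omega^k_Z$. The second term of $\delta_{\chi\kappa}(\cV')$ is thus
\[ (-1)^d\Big((\pi q)_*\big(\xi\cdot\textstyle\sum_k[\Omega^k_Z]\cap[\bar\partial_Z]\big)\Big)_{\chi'} . \]
By \eqref{eq:smooth} on the smooth variety $Z$, this equals \eqref{eq:topterm}. Hence $\delta_\chi(\cV)=0$, and the induction is complete. The case $\Gamma=1$, $Y=X$ is the theorem.\qed

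\end{document}
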